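\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\GG{{\mathbb G}}
\def\cB{{\mathcal B}}
\def\cM{{\mathcal M}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cZ{{\mathcal Z}}
\def\sA{{\mathscr A}}
\def\sB{{\mathscr B}}
\def\sE{{\mathscr E}}
\def\sF{{\mathscr F}}
\def\sG{{\mathscr G}}
\def\sL{{\mathscr L}}
\def\sN{{\mathscr N}}
\def\sO{{\mathscr O}}
\def\sQ{{\mathscr Q}}
\def\vp{\varphi}
\def\Pic{\operatorname{Pic}}
\def\Spec{\operatorname{Spec}}
\def\Sym{\operatorname{Sym}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\LG{\operatorname{LG}}
\def\ord{\operatorname{ord}}
\def\res{\operatorname{res}}
\def\val{\operatorname{val}}
\def\ad{\operatorname{ad}}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
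\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{sit}[thm]{Situation}
\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title{Brill-Noether loci with arbitrary fixed determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Brill-Noether theorem for vector bundles with fixed determinant
which places no condition on the determinant. If the genus is large compared
to the expected codimension, then on a general curve the locus of bundles of
rank $r$ and determinant $\sL$ with at least $k$ sections is irreducible for
every $\sL$, and we compute its dimension. In rank $2$, the answer is
Osserman's modified expected dimension, which is therefore sharp for all
determinants at once. In higher rank, it is the naive expected dimension. For
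special determinants in rank $2$, our bound on the genus is linear in the
expected codimension. The proof combines a positivity property of the moduli
stack of bundles with limit linear series, and with a growth argument which
recovers a meromorphic symplectic form from a failure of transversality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Brill-Noether theorem says that on a general curve of genus $g$, the
line bundles of given degree with a given number of sections form a locus of
the dimension one expects from its determinantal description. For bundles of
rank $r$ and degree $d$ with $k$ sections, the corresponding number is
$$\rho:=r^2(g-1)+1-kk', \qquad \text{where } k':=k-d+r(g-1),$$
and it becomes $\rho-g$ if we fix the determinant to be a line bundle $\sL$.
Already in rank $2$, this prediction can be wrong, by an amount which depends
on $\sL$. Bertram and Feinberg \cite{BF} and Mukai \cite{Mu} found that when
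$\sL$ is the canonical bundle $\omega$, a symplectic form makes
$\binom{k}{2}$ of the equations redundant.

Osserman \cite{Os1} extended this to a bound for arbitrary determinants. Let
$\delta(\sL)$ be the least degree of an effective divisor $\Delta$ with
$h^1(\sL(-\Delta))>0$, so that $\delta(\sL)=0$ if and only if $\sL$ is
special. By Theorem 1.1 of \cite{Os1}, on any curve, each component of the
stack of pairs consisting of a rank-$2$ bundle of determinant $\sL$ and a
$k$-dimensional space of sections has dimension at least
$$\rho^1_{\sL}:=\rho-g+\binom{k-\delta(\sL)}{2}.$$
Here the binomial coefficient is zero if $k-\delta(\sL)\leq 1$. Further lower
bounds appear in \cite{Os1}, \cite{Os2}, \cite{GN} and \cite{Zh}. The aim of
this program, as set out in \cite{Os2}, is to arrive at modified expected
dimensions which are sharp; see also the questions in \cite{Ne}.

Most progress on sharpness has taken the form of existence results. Teixidor
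i Bigas \cite{Te10} constructed components of dimension $\rho-g$ for general
determinants, and the limit linear series stacks of \cite{Os3} were built in
order to construct components of dimension $\rho^1_{\sL}$ for special
determinants, which was then done in \cite{OT}. Such constructions exhibit
one component, for determinants whose degeneration can be controlled, and do
not bound the others. Upper bounds are available for small $k$ (see
\cite{GN}), and for $\sL=\omega$ by the Petri theorem of Teixidor i Bigas
\cite{Te08}, which has recently been applied to the Kodaira dimension of
moduli spaces of curves \cite{Fa}.

The purpose of the present paper is to determine the entire locus, for every
determinant, when the genus is large compared to $kk'$. Denote by
$\cB^k_{r,\sL}$ the moduli stack of bundles of rank $r$ and determinant $\sL$
with at least $k$ linearly independent sections.

\begin{mainthm}\label{thm:main}
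Fix $r\geq 2$ and $d,k,g$ with $k,k'\geq 1$ and
$$g\geq 36(kk'+4)^2.$$
Let $C$ be a general complex curve of genus $g$. Then for every line bundle
$\sL$ of degree $d$ on $C$, the stack $\cB^k_{r,\sL}$ is irreducible, its
general point is a stable bundle with exactly $k$ sections, and
$$\dim \cB^k_{r,\sL}=\begin{cases}\rho^1_{\sL}: & r=2\\
\rho-g: & r\geq 3.\end{cases}$$
\end{mainthm}

The same irreducibility and dimension statements follow for the Brill-Noether
locus in the coarse moduli space of stable bundles. Thus, in this range the
symplectic forms of \cite{Os1} are the only source of excess dimension. In
rank $2$, the dimension exceeds $\rho-g$ precisely when
$\omega\otimes\sL^{-1}$ is a difference of effective divisors of degrees
$k'-2$ and $k-2$.

For determinants which are special, or close to being so, we obtain a much
better bound on the genus.

\begin{mainthm}\label{thm:linear}
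Let $r=2$, fix $d,k,g$ with $k,k'\geq 1$, and let $C$ be a general complex
curve of genus $g$. Then the conclusions of Theorem \ref{thm:main} hold for
every line bundle $\sL$ of degree $d$ on $C$ such that
$$g\geq 12kk'+4k\,\delta(\sL).$$
In particular, if $g\geq 12kk'$, then $\cB^k_{2,\sL}$ is irreducible of
dimension $\rho-g+\binom{k}{2}$ for every special $\sL$.
\end{mainthm}

Some hypothesis on the genus is necessary. Our results do not reach the range
in which $\rho^1_{\sL}$ is close to zero, and we do not know whether a linear
bound suffices in Theorem \ref{thm:main}; see \S\ref{sec:range}.

We now describe the argument, along with the contents of the paper. There are
two obstacles to a proof by degeneration. One is that limits of rank-$2$
bundles are hard to control. The other is that an arbitrary determinant may
specialize to anything, including the canonical bundle, so that
$\delta(\sL)$ cannot be read off from the special fiber.

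In \S\ref{sec:prelim} we give infinitesimal criteria for a bundle to lie on a
unique component of $\cB^k_{r,\sL}$, of the predicted dimension. In
\S\ref{sec:small} we remove the first obstacle. Combining the Atiyah-Bott
generators \cite{AB} with positivity theorems of Fulton and Lazarsfeld
\cite{FL81}, \cite{FL83}, we show that closed substacks of small codimension
in the moduli stack of bundles always meet one another, and always contain
large families of split bundles. It is then enough to verify our criteria on
split bundles, where they concern products of sections of line bundles.

In \S\ref{sec:chains} we study such products with limit linear series of
rank $1$. We follow the order of vanishing of a tensor along a chain of
elliptic curves, an idea which goes back to Eisenbud and Harris \cite{EH83}
and Welters \cite{We}; compare also \cite{Te03}. The new feature is that most
aspects of our line bundles may be chosen freely. In \S\ref{sec:proofs} we
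deduce Theorem \ref{thm:linear}, and then deal with the second obstacle.
Working on the smooth curve, with an argument in the spirit of Castelnuovo's
estimates on Hilbert functions, we show that a single relation among products
of sections either forces $\delta(\sL)$ to be small, or propagates to more
relations than the degeneration allows. This gives Theorem \ref{thm:main} in
rank $2$. The case of higher rank is simpler, and is treated in
\S\ref{sec:complement}. We make no use of \cite{Te08}.

\subsection*{Notational conventions}
Curves are smooth, projective and connected, of genus $g\geq 2$, unless
otherwise indicated. We work over $\CC$, or over a field isomorphic to it. We
always write
$$e:=k'-k=r(g-1)-d.$$
Vector bundles are denoted by script letters. Given line bundles $\sA,\sA'$,
a \textbf{relation} is an element of the kernel of the multiplication map
$H^0(\sA)\otimes H^0(\sA')\to H^0(\sA\otimes\sA')$. The \textbf{rank} of a
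tensor is its rank as a matrix, and we identify $\Sym^2V$ with the symmetric
tensors in $V\otimes V$.

\section{Preliminaries}\label{sec:prelim}

In this section $C$ is an arbitrary curve. We recall the basic properties of
Brill-Noether loci, and give the two local criteria to which we will reduce
our theorems.

\subsection{Brill-Noether loci}\label{sec:bn}
Let $\cM_{r,\sL}$ be the moduli stack of rank-$r$ bundles $\sE$ on $C$
equipped with an isomorphism $\det\sE\cong\sL$. It is smooth and irreducible
of dimension $(r^2-1)(g-1)$, and the locus of bundles which are not stable
has codimension at least $g-1$. The closed substack $\cB^k_{r,\sL}$ is
non-empty, because it contains any direct sum of line bundles having a
summand of large degree. Since it is determinantal, each of its components
has codimension at most $kk'$. In particular, if $kk'<g-1$, then the general
point of every component is stable.

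The involution $\sE\mapsto\omega\otimes\sE^*$ exchanges $k$ and $k'$. In rank
$2$ it replaces $\sN:=\omega\otimes\sL^{-1}$, which has degree $e$, by
$\sN^{-1}$. Now $\delta(\sL)$ is the least degree of the polar divisor of a
nonzero rational section of $\sN$, so it is replaced by $\delta(\sL)+e$, and
$\rho^1_{\sL}$ is unchanged. If $e<0$, this operation decreases both $k$ and
$\delta(\sL)$. In proving Theorems \ref{thm:main} and \ref{thm:linear} we may
therefore assume that $e\geq 0$, and we do so from now on.

Our first criterion is standard.

\begin{lem}\label{lem:petri}
Suppose that $\sE\in\cB^k_{r,\sL}$, and that the trace-free Petri map
$$H^0(\sE)\otimes H^0(\omega\otimes\sE^*)\to H^0(\omega\otimes\ad\sE)$$
is injective. Then $\sE$ lies on a unique component of $\cB^k_{r,\sL}$. This
component has dimension $\rho-g$, and its general point has exactly $k$
sections.
\end{lem}

\begin{proof}
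On a smooth chart around $\sE$, the locus $\cB^k_{r,\sL}$ is the preimage of
the variety of maps with kernel of dimension at least $k$, under a morphism
to $\Hom(H^0(\sE),H^1(\sE))$ whose differential is dual to the above map. The
morphism is thus smooth at $\sE$. The assertions follow from the
corresponding properties of generic determinantal varieties, which are
normal.
\end{proof}

\subsection{The modified expected dimension}
We now take $r=2$, and work in the following situation.

\begin{sit}\label{sit:sigma}
Set $\delta=\delta(\sL)$, and fix a nonzero rational section $\sigma$ of
$\omega\otimes\sL^{-1}$ whose polar divisor $\Delta_\infty$ has degree
$\delta$. Let $\Delta_0$ be its zero divisor, which has degree $\delta+e$.
\end{sit}

\begin{defn}\label{def:S}
Denote by $\cS\subseteq\cM_{2,\sL}$ the locus of bundles $\sE$ for which the
kernel of
$$\Sym^2H^0(\sE(\Delta_0))\to H^0\big(\Sym^2(\sE(\Delta_0))\big)$$
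contains a nonzero tensor of rank at most $2k$.
\end{defn}

The symplectic construction in the next proof is that of \cite{BF},
\cite{Mu} and \cite{Os1}, and the lower bound is the version for bundles of
Theorem 1.1 of \cite{Os1}. What we need in addition is the last assertion.

\begin{prop}\label{prop:symplectic}
The locus $\cS$ is closed, and every component of $\cB^k_{2,\sL}$ has
dimension at least $\rho^1_{\sL}$. If
$\sE\in\cB^k_{2,\sL}\smallsetminus\cS$, then $\sE$ lies on a unique component
of $\cB^k_{2,\sL}$; this component has dimension $\rho^1_{\sL}$, and its
general point has exactly $k$ sections.
\end{prop}

\begin{proof}
We may restrict to a quasicompact open substack $\cU$ of $\cM_{2,\sL}$.
Choose a reduced effective divisor $D$, disjoint from
$\Delta_0+\Delta_\infty$, such that $n:=2\deg D\geq k$ and
$H^0(\sE(-D-\Delta_\infty))=0$ for all $\sE\in\cU$. By Serre duality, we also
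have $H^1(\sE(D+\Delta_0))=0$. The vector space
$$\Sigma=H^0\big(\sE(D+\Delta_0)/\sE(-D-\Delta_\infty)\big)$$
has dimension $2(n+2\delta+e)$, and carries the symplectic form
$\langle s,s'\rangle=\sum\res(\sigma\, s\wedge s')$, the sum being over the
support of $D+\Delta_0+\Delta_\infty$. By the residue theorem and
Riemann-Roch, $H_{\sE}:=H^0(\sE(D+\Delta_0))$ is a Lagrangian subspace. Set
$$F=H^0\big(\sE/\sE(-D-\Delta_\infty)\big),\qquad R=F\cap F^\perp.$$
Then $R$ is the part of $F$ supported on $D$, so $\dim R=n$, and $F/R$ is
symplectic of dimension $2\delta$. We have
$$H_{\sE}\cap F=H^0(\sE),\qquad H_{\sE}\cap R^\perp=H^0(\sE(\Delta_0)).$$
The spaces $H_{\sE}$ form a vector bundle on $\cU$, and the tensors of
Definition \ref{def:S} are defined by closed conditions in the
projectivization of $\Sym^2H_{\sE}$. Hence $\cS$ is closed.

Let $\cU'\to\cU$ be the smooth cover, with connected fibers, parametrizing
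isomorphisms $\sE\cong\sO\oplus\sL$ over the finite scheme
$2D+\Delta_0+\Delta_\infty$ which respect determinants. Over $\cU'$, the pair
$(\Sigma,F)$ and the form are constant, so $\sE\mapsto H_{\sE}$ defines a
morphism $h$ from $\cU'$ to the Lagrangian Grassmannian $\LG(\Sigma)$. The
Brill-Noether locus is $h^{-1}(X)$, where $X=\{H:\dim H\cap F\geq k\}$.

Let $\widetilde X$ parametrize triples $(\Lambda,V,H)$, where
$\Lambda\subseteq F/R$ is Lagrangian, $V$ is a $k$-dimensional subspace of
the preimage of $\Lambda$ in $F$, and $H\in\LG(\Sigma)$ contains $V$. This is
a tower of Grassmannian and Lagrangian Grassmannian bundles, so it is smooth,
projective and irreducible, with
\begin{align*}
\dim\widetilde X-\dim\LG(\Sigma)
&=\binom{\delta+1}{2}+k(n+\delta-k)-k(n+2\delta+e)+\binom{k}{2}\\
&=-kk'+\binom{k-\delta}{2}+f.
\end{align*}
Here $f=\binom{\delta-k+1}{2}$ if $k\leq\delta$, and $f=0$ otherwise. The
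image of $\widetilde X$ in $\LG(\Sigma)$ is $X$. A point of the fiber over
$H\in X$ is given by any $k$-dimensional $V\subseteq H\cap F$, together with
any $\Lambda$ containing its image. Thus this fiber is connected, of
dimension at least
\begin{equation}\label{eq:fiber}
f+k\big(\dim(H\cap F)-k\big).
\end{equation}

If $k\leq\delta$, the asserted lower bound is the determinantal one. If
$k>\delta$, write $\Sigma$ as an orthogonal sum
$(R\oplus R^*)\oplus F/R\oplus F^\perp/R$, and take $H$ to be a sum of
Lagrangian subspaces of the three summands, with the first meeting $R$ in
dimension $k-\delta$. The fiber over this $H$ is a point. Hence $X$ has
codimension $kk'-\binom{k-\delta}{2}$ in the smooth variety $\LG(\Sigma)$,
and the lower bound follows.

Now let $\sE\in\cB^k_{2,\sL}\smallsetminus\cS$, and write $H=H_{\sE}$. We
claim that $h$ and $\widetilde X\to\LG(\Sigma)$ are transverse at each point
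of $\widetilde X$ over $H$. Suppose that
$q\in\Sym^2H=T^*_H\LG(\Sigma)$ annihilates the images of both differentials.
For $a\in R$ and $b\in\Sigma$, the element
$s\mapsto\langle a,s\rangle b+\langle b,s\rangle a$ of
$\mathfrak{sp}(\Sigma)$ preserves $F$, and therefore induces a vector field
on $\widetilde X$. It follows that $q$, viewed as a bilinear form on $H^*$,
vanishes on the pair $(\langle a,\cdot\rangle,\langle b,\cdot\rangle)$. As
$b$ is arbitrary, this says that
$$q\in\Sym^2(H\cap R^\perp)=\Sym^2H^0(\sE(\Delta_0)).$$
Next, varying $H$ with $\Lambda$ and $V$ fixed, we find that $q$ maps to zero
in $\Sym^2(H/V)$, so $q$ has rank at most $2k$.

Finally, let $x$ be a point outside $D+\Delta_0+\Delta_\infty$, with local
coordinate $z$, and let $\xi\in\mathfrak{sl}(\sE|_x)$. Regluing $\sE$ at $x$
by $1+\epsilon\xi/z$ gives a tangent vector to $\cU'$. A section $s\in H$
deforms to $s+\epsilon\dot s$, where $\dot s$ has polar part $\xi s(x)/z$ at
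$x$. By the residue theorem, the corresponding tangent vector to
$\LG(\Sigma)$ is the symmetric form
$$(s,s')\mapsto\langle\dot s,s'\rangle
=-\sigma(x)\,\big(\xi s(x)\big)\wedge s'(x).$$
As $\xi$ varies, we obtain the pullbacks of all symmetric forms on $\sE|_x$.
Thus the image of $q$ in $H^0(\Sym^2(\sE(\Delta_0)))$ vanishes at every such
$x$, and is zero. Since $\sE\notin\cS$, we get $q=0$, proving the claim.

The fibered product $\cU'\times_{\LG(\Sigma)}\widetilde X$ is therefore
smooth along the fiber over $\sE$, of dimension
$\dim\cU'-kk'+\binom{k-\delta}{2}+f$. This fiber is connected, so it meets
only one irreducible component. By properness, the image of that component
coincides with $h^{-1}(X)$ near $\sE$, which gives uniqueness. Comparing
\eqref{eq:fiber} with the lower bound already proved, we see that the image
has codimension exactly $kk'-\binom{k-\delta}{2}$, and that its general point
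has exactly $k$ sections.
\end{proof}

\section{Substacks of small codimension}\label{sec:small}

We continue to work on an arbitrary curve $C$, with $r\geq 2$. The goal of
this section is to show that a closed substack of $\cM_{r,\sL}$ of
codimension at most $g$ cannot avoid the split bundles. Every quasicompact
open substack of $\cM_{r,\sL}$ is a quotient of a smooth variety by a linear
algebraic group, so cycle classes and refined pullbacks are available in
their equivariant form.

\subsection{Positivity}
By Atiyah and Bott (see \S\S 2 and 9 of \cite{AB}), the ring
$H^*(\cM_{r,\sL},\QQ)$ is generated by the K\"unneth components of the Chern
classes $c_2,\dots,c_r$ of the universal bundle.

\begin{notn}
Let $\eta\in H^2(C)$ be the class of a point, and let
$\alpha\in H^2(\cM_{r,\sL},\QQ)$ be the coefficient of $\eta$ in $c_2$.
Denote by $\theta$ the theta class on any component of $\Pic(C)$. We always
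normalize Poincar\'e bundles to be trivial over a fixed point of $C$.
\end{notn}

The first Chern class of a Poincar\'e bundle is then a multiple of $\eta$
plus a class $\gamma$ satisfying $\gamma^2=-2\theta\eta$ and $\gamma\eta=0$
(see Chapter VIII of \cite{ACGH}). Given a bundle $\sF$ of rank $r-1$ and an
integer $n$, consider the morphism
\begin{equation}\label{eq:iota}
\iota:\Pic^n(C)\to\cM_{r,\sL},\qquad
\sA\mapsto(\sF\otimes\sA)\oplus\sQ,
\end{equation}
where $\sQ=\sL\otimes\det(\sF\otimes\sA)^{-1}$. The corresponding family of
bundles has $c_2=r(r-1)\theta\eta$, and $c_j=0$ for $j\geq 3$. Hence
$\iota^*\alpha=r(r-1)\theta$, and all the other generators pull back to zero.

\begin{prop}\label{prop:positive}
Let $\cZ\subseteq\cM_{r,\sL}$ be an irreducible closed substack of
codimension $c\leq g$. In any expression of $[\cZ]$ as a polynomial in the
Atiyah-Bott generators, the coefficient of $\alpha^c$ is positive.
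\end{prop}

We will use two theorems of Fulton and Lazarsfeld. First, for $n<0$, the
vector bundle on $\Pic^n(C)$ with fibers $H^1(\sA)$ is ample (\cite{FL81};
see also \S VII.2 of \cite{ACGH}). Second, given an ample vector bundle on a
projective variety, and in it a non-empty closed cone of pure dimension at
least the rank, the intersection of the cone with the zero section has
positive degree with respect to any ample class (\cite{FL83}; see also
Theorem 12.1 of \cite{Fu}).

\begin{proof}
It suffices to find one morphism \eqref{eq:iota} for which $\iota^*[\cZ]$ has
positive degree. Let $\cT$ be the stack of semistable bundles of rank $r-1$
and degree $0$, which is irreducible and quasicompact, and take $n\ll 0$. The
spaces $\Ext^1(\sQ,\sF\otimes\sA)$ form a vector bundle $E$ over
$\cT\times\Pic^n(C)$, and the universal extension defines a morphism
$E\to\cM_{r,\sL}$. This morphism is smooth, because
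$\Ext^1(\sF\otimes\sA,\sQ)=0$, so that the subbundle $\sF\otimes\sA$ extends
to every deformation of the middle term. Consequently, for general $\sF$, the
preimage $Z_{\sF}$ of $\cZ$ in the vector bundle $E_{\sF}$ over $\Pic^n(C)$
has pure codimension $c$, and its class is the pullback of $[\cZ]$.

Rescaling an extension class does not change the middle term, so $Z_{\sF}$ is
a cone. To see that it is non-empty, fix $\sE\in\cZ$ before choosing $n$.
Then $\sE\otimes(\sF\otimes\sA)^*$ is globally generated for all $\sF$ and
$\sA$, so a general map $\sF\otimes\sA\to\sE$ is injective on every fiber.

Finally, if $\sF$ is trivial, then $E_{\sF}$ is a direct sum of pullbacks of
an ample bundle under the finite map
$\sA\mapsto\sA^{\otimes r}\otimes\sL^{-1}$, so it is ample. The same then
holds for general $\sF$. As $\iota$ is the restriction of
$E_{\sF}\to\cM_{r,\sL}$ to the zero section, the class $\iota^*[\cZ]$ has
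positive degree.
\end{proof}

\subsection{Split bundles}
Although Proposition \ref{prop:positive} was proved using very unstable
bundles, it gives information on split bundles of all degrees.

\begin{cor}\label{cor:split}
Let $\cZ\subseteq\cM_{r,\sL}$ be an irreducible closed substack of
codimension $c\leq g$.
\begin{enumerate}
\item[(i)] If $\cZ'$ is an irreducible closed substack of codimension
$c'\leq g-c$, then $\cZ\cap\cZ'$ is non-empty, and each of its components has
codimension at most $c+c'$.
\item[(ii)] If $r=2$, then for every $n$, the closed subset
$$\{\sA\in\Pic^n(C):\sA\oplus(\sL\otimes\sA^{-1})\in\cZ\}$$
supports an algebraic cycle whose cohomology class is a nonzero multiple of
$\theta^c$.
\item[(iii)] There is an integer $m$ with $1\leq m\leq c/2+1$ such that $\cZ$
contains every bundle $\sA\oplus\sB\oplus\sG$ of determinant $\sL$ in which
$\sA$ and $\sB$ are line bundles, $\chi(\sA)=m$, and $\sG$ has rank $r-2$ and
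$\chi(\sG)=0$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), the class $[\cZ]\cdot[\cZ']$ pulls back under $\iota$ to a positive
multiple of $\theta^{c+c'}$, so it is nonzero. The bound on codimension holds
because $\cM_{r,\sL}$ is smooth. For (ii), take the refined pullback of $\cZ$
under \eqref{eq:iota}, with $\sF=\sO$.

For (iii), let $\GG_m$ act on $\sE=\sA\oplus\sB\oplus\sG$ with weights
$1,-1,0$. This defines a morphism $B\GG_m\to\cM_{r,\sL}$. Write
$H^*(B\GG_m,\QQ)=\QQ[h]$, and set $n=\deg\sA-\deg\sB=2m+e$. The universal
bundle pulls back to a bundle with total Chern class
$$(1+h+\deg\sA\cdot\eta)(1-h+\deg\sB\cdot\eta)(1+\deg\sG\cdot\eta).$$
Thus $\alpha$ pulls back to $-nh$, while every other generator pulls back to
a multiple of $h^2$ which does not depend on $m$. By Proposition
\ref{prop:positive}, the pullback of $[\cZ]$ is $p(n)h^c$, where $p$ is a
polynomial of degree exactly $c$ which is either even or odd. It has at most
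$c/2$ positive roots, so $p(2m+e)\neq 0$ for some $m$ in the stated range.
Since $[\cZ]$ vanishes on the complement of $\cZ$, we conclude that for this
$m$ we have $\sE\in\cZ$.
\end{proof}

\section{Relations on chains of curves}\label{sec:chains}

We now specialize to the generic curve, and prove two bounds on relations
among sections of line bundles. The first excludes certain relations of small
rank outside a locus of large codimension. The second bounds the dimension of
the space of all relations.

\subsection{Aspects of tensors}
The following will be in force for the rest of the paper.

\begin{sit}\label{sit:chain}
Let $X_0$ be a chain of elliptic curves $Y_1,\dots,Y_g$, with points
$P_i,Q_i\in Y_i$ such that $P_i-Q_i$ is not torsion, and with $Q_i$ glued to
$P_{i+1}$. Let $X\to\Spec\CC[[t]]$ be a smoothing of $X_0$ with regular total
space, and with sections $P,Q$ through $P_1,Q_g$. We choose it so that its
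generic fiber maps to the generic point of the moduli space of curves. Let
$K$ be the field of Puiseux series, with $\val(t)=1$, and set $C=X_K$.
\end{sit}

Such a smoothing is obtained from a formal arc with algebraically independent
coordinates in the deformation space of $X_0$. The field $K$ is isomorphic to
$\CC$, so the preceding sections apply to $C$. Moreover, it is enough to
prove Theorems \ref{thm:main} and \ref{thm:linear} for this curve. Indeed, by
\S\ref{sec:bn} their conclusions may be checked on the stable locus, so for
given $r,d,k$ the curves satisfying them form a constructible subset of the
moduli space.

Let $\sA$ be a line bundle of degree $a$ on $C$. Since $X_0$ is of compact
type, after a finite base change $\sA$ has an extension $\sA_1$ to $X$ of
degree $a$ on $Y_1$ and degree $0$ on the other components. Set
$\sA_{i+1}=\sA_i(-a(Y_{i+1}+\dots+Y_g))$, where the divisor is pulled back
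from $X$. The \textbf{aspects} of $\sA$ are the line bundles
$\sA^i=\sA_i|_{Y_i}$, of degree $a$. The module $H^0(\sA_i)$ is a lattice in
$H^0(\sA)$, and its reduction maps injectively to $H^0(Y_i,\sA^i)$. The
images form a limit linear series \cite{EH86}.

\begin{defn}
Let $\sA,\sA'$ be line bundles on $C$ of degrees $a,a'$, and let
$\vp\in H^0(\sA)\otimes H^0(\sA')$ be nonzero. Rescale $\vp$ to be primitive
in $H^0(\sA_i)\otimes H^0(\sA'_i)$. Its reduction is a nonzero tensor
$$\vp^i\in H^0(Y_i,\sA^i)\otimes H^0(Y_i,\sA'^i),$$
well defined up to scalar. The \textbf{leading form} of $\vp^i$ at
$y\in Y_i$ is the homogeneous part of lowest degree in its Taylor expansion
at $(y,y)$, and $\ord_y\vp^i$ is this degree. The \textbf{level} of $\vp$ on
$Y_i$ is
$$\lambda_i=\ord_{P_i}\vp^i-2(i-1).$$
Writing the leading form at $P_i$ as
$\sum_j w_j\,v^{j+i-1}\otimes v^{\lambda_i-j+i-1}$, with $v$ a local
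coordinate, we call $w^i=(w_j)_{j\in\ZZ}$ the \textbf{leading vector} of
$\vp$ on $Y_i$.
\end{defn}

Up to scalar, $w^i$ is independent of all choices. If $\vp$ is a relation, or
is symmetric, then the same holds for $\vp^i$. Also, the rank of $\vp^i$ is
at most that of $\vp$. If $\vp^i\in V\otimes V'$, then by using bases with
distinct vanishing orders we see that the exponents in the leading form
belong to the vanishing sequences of $V$ and $V'$. In particular, the number
of nonzero entries of $w^i$ is at most the rank of $\vp$.

\begin{lem}\label{lem:node}
For $i<g$, we have $\ord_{Q_i}\vp^i+\ord_{P_{i+1}}\vp^{i+1}\geq a+a'$.
Suppose that equality holds. Then:
\begin{enumerate}
\item[(i)] if the leading form of $\vp^i$ at $Q_i$ is
$\sum b_{jl}\,u^j\otimes u^l$, that of $\vp^{i+1}$ at $P_{i+1}$ is
proportional to $\sum b_{jl}\,v^{a-j}\otimes v^{a'-l}$;
\item[(ii)] if $\vp$ is primitive in the $i$th lattice, and
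$\mu'=\ord_{P_{i+1}}\vp^{i+1}$, then $t^{\mu'}\vp$ is primitive in the
$(i+1)$st.
\end{enumerate}
\end{lem}

\begin{proof}
Choose formal coordinates with $uv=t$ at the node, where $u$ restricts to a
coordinate on $Y_i$. Using local generators of $\sA_i$ and $\sA'_i$, expand
$\vp=\sum_{j,l\in\ZZ}b_{jl}\,u^j\otimes u^l$ with $b_{jl}\in K$. We may
assume that $\vp$ is primitive in the $i$th lattice. Then
$\val(b_{jl})\geq 0$, and $\mu:=\ord_{Q_i}\vp^i$ is the least $j+l$ with
$\val(b_{jl})=0$.

Multiplying the generators by $u^a$ and $u^{a'}$ gives generators of
$\sA_{i+1}$ and $\sA'_{i+1}$, in terms of which
$$\vp=\sum b_{jl}\,t^{j+l-a-a'}\,v^{a-j}\otimes v^{a'-l}.$$
Thus $\vp^{i+1}$ is made up of the terms for which $\val(b_{jl})+j+l$ is
minimal. The minimum is at most $\mu$, so these terms have $j+l\leq\mu$,
which gives the inequality. If equality holds, then one of them has
$j+l=\mu$, so the minimum is equal to $\mu$. Both (i) and (ii) follow.
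\end{proof}

Taking $\sA'=\sO$, we may also apply the lemma to a single section of $\sA$.

\subsection{General aspects}
We say that a line bundle on $Y_i$ is \textbf{ordinary} if it is not
associated to a divisor supported on $\{P_i,Q_i\}$.

\begin{notn}
Suppose that $\sA^i$ and $\sA'^i$ are ordinary, and fix trivializations and a
coordinate at $P_i$. For $j\in\ZZ$, let $s_j$ be the unique rational section
of $\sA^i$ which is regular away from $P_i,Q_i$, has order $j+i-1$ and
leading coefficient $1$ at $P_i$, and has order $a-i-j$ at $Q_i$. Define
$s'_j$ likewise for $\sA'^i$. For $\lambda\in\ZZ$ and a finitely supported
vector $w=(w_j)_{j\in\ZZ}$, set
$$m^i_\lambda(w)=\sum_jw_j\,s_js'_{\lambda-j}.$$
Let $T^i_\lambda$ be the invertible diagonal operator which multiplies $w_j$
by the leading coefficient of $s_js'_{\lambda-j}$ at $Q_i$.
\end{notn}

Up to scalar, $m^i_\lambda$ and $T^i_\lambda$ depend only on $\sA^i$ and
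$\sA'^i$.

\begin{lem}\label{lem:level}
Suppose that $\sA^i$ and $\sA'^i$ are ordinary, and let $\vp$ be a nonzero
relation. If $i<g$, then $\lambda_{i+1}\geq\lambda_i$. If moreover
$\lambda_{i+1}=\lambda_i=\lambda$, then $m^i_\lambda(w^i)=0$, and $w^{i+1}$
is proportional to $T^i_\lambda w^i$. If $i=g$, then
$\lambda_g\leq\chi(\sA)+\chi(\sA')-2$.
\end{lem}

\begin{proof}
Those $s_j$ which are regular form a basis of $H^0(Y_i,\sA^i)$, with distinct
orders at $P_i$ and distinct orders at $Q_i$, and similarly for the $s'_l$.
Expanding $\vp^i$ in the $s_j\otimes s'_l$, we find that
$$\ord_{P_i}\vp^i+\ord_{Q_i}\vp^i\leq a+a'-2,$$
with equality if and only if
$\vp^i=\sum_jw^i_j\,s_j\otimes s'_{\lambda_i-j}$. All the assertions follow
from this and Lemma \ref{lem:node}.
\end{proof}

We now allow $\sA$ to vary, with $\sA'$ tied to it in one of two ways.

\begin{sit}\label{sit:types}
Fix a line bundle $\sN$ on $C$. We consider pairs $(\sA,\sA')$ of
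\textbf{type I}, meaning that $\sA'=\sN\otimes\sA$, or of \textbf{type II},
meaning that $\sA'=\sN\otimes\sA^{-1}$. In either case $\sA'^i$ is determined
by $\sA^i$. Denote by $\Omega^i_\lambda$ the space of finitely supported
vectors $w$ such that $m^i_\lambda(w)=0$ for every $\sA^i\in\Pic^a(Y_i)$ for
which $\sA^i$ and $\sA'^i$ are ordinary.
\end{sit}

\begin{lem}\label{lem:omega}
In type II, we have $\Omega^i_\lambda=0$. In type I, there is an integer
$\tau$ such that every $w\in\Omega^i_\lambda$ satisfies $w_j=-w_{\tau-j}$ for
all $j$, and if $\sN=\sO$ we may take $\tau=\lambda$.
\end{lem}

\begin{proof}
Let $\sA^i$ vary in a Poincar\'e family trivialized at $P_i$. Then $s_j$
depends rationally on $\sA^i$. It is never zero, and has a pole at precisely
one point of $\Pic^a(Y_i)$, namely
$$p_j:=\sO\big((j+i)P_i+(a-i-j)Q_i\big)=p_0+j\zeta,
\qquad \zeta:=P_i-Q_i.$$
These points are distinct, since $\zeta$ is not torsion. In the same way,
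$s'_{\lambda-j}$ has a single pole, at a point of the form $p'-j\zeta$ in
type I, and $p'+j\zeta$ in type II. The poles of $s_js'_{\lambda-j}$ are
exactly those of its two factors. If $w\in\Omega^i_\lambda$, then each pole
of a nonzero term of $m^i_\lambda(w)$ must also be a pole of another nonzero
term. If $p'$ is not one of the $p_j$, this forces $w=0$, so we may assume
that $p'=p_\tau$.

In type II, the $j$th term has poles $p_j$ and $p_{j+\tau}$. Suppose that
$w\neq 0$, and choose $j$ in its support, maximal if $\tau\geq 0$ and minimal
otherwise. Then $p_{j+\tau}$ is a pole of no other nonzero term, a
contradiction.

In type I, the $j$th term has poles $p_j$ and $p_{\tau-j}$, which it shares
only with the $(\tau-j)$th term. The zeros of $s_js'_{\lambda-j}$ away from
$P_i$ and $Q_i$ are the two points with classes $\sA^i-p_j+P_i$ and
$\sA^i-p_{\tau-j}+P_i$. Thus the products indexed by $j$ and $\tau-j$ have
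the same divisor and the same leading coefficient, and are equal. We conclude
that $w_j=-w_{\tau-j}$. If $\sN=\sO$, then $p'=p_\lambda$.
\end{proof}

We next make precise how general we need the aspects to be. Given
$\lambda\in\ZZ$, a finite set $J\subseteq\ZZ$, and $i,n$ with $i+n-1\leq g$,
set
$$U_{\lambda,J}(i,n)=\big\{w\in\CC^J:
m^{i+\nu}_\lambda\big(T^{i+\nu-1}_\lambda\cdots T^i_\lambda w\big)=0
\text{ for }0\leq\nu<n\big\}.$$
This is defined when the aspects on $Y_i,\dots,Y_{i+n-1}$ are ordinary, and
depends only on these aspects. By Lemma \ref{lem:level}, if a relation has
level $\lambda$ on each of $Y_i,\dots,Y_{i+n}$, and $w^i$ is supported in
$J$, then $w^i\in U_{\lambda,J}(i,n)$.

\begin{defn}\label{def:general}
In Situation \ref{sit:types}, the pair $(\sA,\sA')$ is
\textbf{general beyond $c$} if $\sA^i$ and $\sA'^i$ are ordinary for all
$i>c$, and if for all $\lambda,J$ and $c<i\leq i+n\leq g$, we have
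$$U_{\lambda,J}(i,n+1)=U_{\lambda,J}(i,n)\quad\text{only if}\quad
T^{i+n-1}_\lambda\cdots T^i_\lambda\,U_{\lambda,J}(i,n)
\subseteq\Omega^{i+n}_\lambda.$$
\end{defn}

\begin{rem}\label{rem:general}
This is a condition on $\sA^{c+1},\dots,\sA^g$ alone. A vector outside
$\Omega^i_\lambda$ is killed by $m^i_\lambda$ for only finitely many $\sA^i$,
so the condition is met if we choose these aspects in order, each avoiding a
countable set determined by its predecessors. In particular, finitely many
such conditions can be met simultaneously.
\end{rem}

\subsection{Two bounds on relations}
Both bounds come from the same count. The level of a relation never decreases
along the general part of the chain, and it can remain constant only for a
limited number of components.

\begin{prop}\label{prop:lowrank}
Let $0\leq c\leq g$, and suppose that $(\sA,\sA')$ is general beyond $c$. Let
$\vp$ be a nonzero relation of rank at most $\ell$. Assume that the pair is
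of type II, or else that it is of type I with $\sN=\sO$ and that $\vp$ is
symmetric. Then
$$g\leq 5c+\ell\cdot\max\{0,\chi(\sA)+\chi(\sA')-1\}.$$
\end{prop}

\begin{proof}
We may assume that $c<g$. By Lemma \ref{lem:level},
$$\lambda_{c+1}\leq\dots\leq\lambda_g\leq\chi(\sA)+\chi(\sA')-2.$$
For each value $\lambda$ in this sequence, let $i>c$ be the first index with
$\lambda_i=\lambda$, and let $J_\lambda$ be the support of $w^i$. We claim
that $\lambda$ occurs at most $|J_\lambda|$ times. Otherwise, $w^i$ is a
nonzero element of $U_{\lambda,J_\lambda}(i,|J_\lambda|)$, so the decreasing
sequence of subspaces $U_{\lambda,J_\lambda}(i,n)$ of $\CC^{J_\lambda}$ fails
to drop at some step $n<|J_\lambda|$. Then $w^{i+n}\in\Omega^{i+n}_\lambda$.
This contradicts Lemma \ref{lem:omega}: in type II that space is zero, while
in type I the nonzero vector $w^{i+n}$ is symmetric under
$j\mapsto\lambda-j$. The claim follows, and gives
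$$g-c\leq\sum_\lambda|J_\lambda|.$$
We always have $|J_\lambda|\leq\ell$, so it remains to show that
$\sum_{\lambda<0}|J_\lambda|\leq 4c$.

Consider the limit linear series of $H^0(\sA)$. Let $b^i_1<\dots<b^i_h$ be
its vanishing sequence at $P_i$, and $\bar b^i_1>\dots>\bar b^i_h$ its
vanishing sequence at $Q_i$. We have $\bar b^i_p+b^{i+1}_p\geq a$ by
\cite{EH86}. For each $p$, some nonzero section of $\sA^i$ vanishes to order
at least $b^i_p$ at $P_i$ and at least $\bar b^i_p$ at $Q_i$. Hence
$b^i_p+\bar b^i_p\leq a$, with equality for at most one $p$, and for none if
$\sA^i$ is ordinary. Thus the numbers $o^i_p:=b^i_p-(i-1)$ are nonnegative
for $i=1$, and do not decrease with $i$, except that at each of the first $c$
steps one of them may drop by $1$. Setting
$\epsilon_p=\max\{0,-o^{c+1}_p\}$, we find
$$\sum_p\epsilon_p\leq c,\qquad\text{and}\qquad
o^i_p\geq-\epsilon_p\ \text{ for } i>c.$$
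Define $o'^i_p$ and $\epsilon'_p$ in the same way for $\sA'$.

If $j\in J_\lambda$, then $j$ is one of the $o^i_p$ and $\lambda-j$ is one of
the $o'^i_p$, and at least one of the two is at most $\lambda/2$. Therefore,
for $\lambda<0$,
$$|J_\lambda|\leq\#\{p:2\epsilon_p\geq-\lambda\}
+\#\{p:2\epsilon'_p\geq-\lambda\}.$$
Summing over $\lambda<0$ gives at most
$2\sum\epsilon_p+2\sum\epsilon'_p\leq 4c$, as required.
\end{proof}

The point of the second bound is that it holds for every $\sN$, regardless of
how $\sN$ specializes.

\begin{prop}\label{prop:half}
Let $\sN$ be a line bundle of degree $e\geq 0$ on $C$, and let $m\geq 1$
satisfy $g>m(m+e)$. If $\sA$ is a general line bundle with $\chi(\sA)=m$,
then the space of relations in $H^0(\sA)\otimes H^0(\sN\otimes\sA)$ has
dimension at most $m(m+e)/2$.
\end{prop}

\begin{proof}
Set $\sA'=\sN\otimes\sA$. Since the relative Picard scheme is smooth, we can
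choose $\sA$ so that $(\sA,\sA')$ is general beyond $0$. In the notation of
the previous proof, we then have $0\leq o^1_p\leq o^g_p\leq m-1$, so
$h^0(\sA)=m$. Likewise $h^0(\sA')=m+e$. By semicontinuity, it is enough to
prove the bound for this $\sA$.

For $0\leq j<m$, choose a nonzero $f_j\in H^0(\sA(-jP-(m-1-j)Q))$, primitive
in the first lattice. The order of $f^i_j$ at $P_i$ is at least $j$ for
$i=1$, increases by at least $1$ at each step by Lemma \ref{lem:node}, and is
at most $j+g-1$ for $i=g$. So equality holds throughout, and $f^i_j$ is a
nonzero multiple of $s_j$ for all $i$. In particular, suitable multiples of
the $f_j$ form a basis of each lattice. Choose $f'_l$, for $0\leq l<m+e$, in
the same way. By Lemma \ref{lem:node} (ii), the power of $t$ needed to make
$f_j\otimes f'_l$ primitive in the $i$th lattice depends only on $i$ and
$j+l$.

Let $J_\lambda$ now be the set of $j$ with $0\leq j<m$ and
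$0\leq\lambda-j<m+e$, and set $n_\lambda=\lceil|J_\lambda|/2\rceil$. Choose
general subspaces $W_\lambda\subseteq\CC^{J_\lambda}$ of dimension
$n_\lambda$. Let $W$ be the space of tensors $\sum b_{jl}f_j\otimes f'_l$
such that $(b_{j,\lambda-j})_j\in W_\lambda\otimes K$ for all $\lambda$. Then
$\dim W\geq m(m+e)/2$, so it suffices to show that $W$ contains no nonzero
relation.

By the previous discussion of scaling, there are invertible diagonal matrices
$D_{i,\lambda}$, independent of the $W_\lambda$, with the following property:
if $\vp\in W$ has level $\lambda$ on $Y_i$, then
$w^i\in D_{i,\lambda}W_\lambda$. On the other hand, Lemma \ref{lem:omega}
implies that each $\Omega^i_\lambda\cap\CC^{J_\lambda}$ has dimension at most
$\lfloor|J_\lambda|/2\rfloor$. It then follows from Definition
\ref{def:general} that
$$\dim U_{\lambda,J_\lambda}(i,n_\lambda)\leq\lfloor|J_\lambda|/2\rfloor$$
whenever this space is defined, so it meets $D_{i,\lambda}W_\lambda$ only in
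zero. Thus a nonzero relation in $W$ could have level $\lambda$ on at most
$n_\lambda$ components. This would give
$g\leq\sum_\lambda n_\lambda\leq m(m+e)$, contrary to hypothesis.
\end{proof}

\section{Brill-Noether loci in rank $2$}\label{sec:proofs}

We are now ready to prove our main results in rank $2$, on the curve $C$ of
Situation \ref{sit:chain}.

\subsection{Special and nearly special determinants}

\begin{prop}\label{prop:S-codim}
In Situation \ref{sit:sigma}, if $\cS$ contains an irreducible closed
substack of codimension $c\leq g$ in $\cM_{2,\sL}$, then
$$g\leq 5c+2k(2\delta+e).$$
\end{prop}

\begin{proof}
We consider split bundles $\sE$ of determinant $\sL$, written as
$\sE(\Delta_0)=\sA\oplus\sB$, with
$$\chi(\sA)=\delta+\lceil e/2\rceil,\qquad
\sB=\sL(2\Delta_0)\otimes\sA^{-1},\qquad
\chi(\sB)=\delta+\lfloor e/2\rfloor.$$
The pairs $(\sA,\sA)$ and $(\sB,\sB)$ are of type I, and $(\sA,\sB)$ is of
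type II. By Remark \ref{rem:general}, we can prescribe aspects
$\sA^{c+1},\dots,\sA^g$ which make all three pairs general beyond $c$.

We claim that there is an $\sA$ with these aspects such that $\sE\in\cS$. By
Corollary \ref{cor:split} (ii), the closed set $Z$ of all $\sA$ with
$\sE\in\cS$ supports a cycle whose class is a nonzero multiple of $\theta^c$.
The relative Picard scheme of $X$ in a fixed multidegree is smooth and
proper, and taking aspects identifies its special fiber with a product
$\prod_i\Pic^a(Y_i)$ of elliptic curves, on which $\theta$ is the product
polarization. Cycle classes are compatible with specialization (see \S 20.3
of \cite{Fu}), so the special fiber of the closure of $Z$ also supports a
cycle whose class is a nonzero multiple of $\theta^c$. The locus where the
last $g-c$ coordinates take the prescribed values has intersection number
$c!$ with $\theta^c$, so it meets the closure of $Z$. A point of intersection
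is the specialization of a $K$-valued point of $Z$, and the claim follows.

For this $\sE$, take a tensor as in Definition \ref{def:S}. Its three
components, in $\Sym^2H^0(\sA)$, $H^0(\sA)\otimes H^0(\sB)$ and
$\Sym^2H^0(\sB)$, are relations of rank at most $2k$, and at least one of
them is nonzero. Since $2\chi(\sA)-1\leq 2\delta+e$, Proposition
\ref{prop:lowrank} gives the desired inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $\cZ$ and $\cZ'$ be components of $\cB^k_{2,\sL}$, not necessarily
distinct. By Corollary \ref{cor:split} (i), their intersection has a
component of codimension at most $2kk'$. Since $e<k'$, we have
$$10kk'+2k(2\delta+e)<12kk'+4k\delta\leq g,$$
so by Proposition \ref{prop:S-codim} there is a bundle in $\cZ\cap\cZ'$ which
is not in $\cS$. By Proposition \ref{prop:symplectic}, we have $\cZ=\cZ'$,
this component has dimension $\rho^1_{\sL}$, and its general point has
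exactly $k$ sections. Stability was noted in \S\ref{sec:bn}.
\end{proof}

\subsection{Recovering the symplectic form}
If $\sN$ has a rational section $\sigma$ with polar divisor $\Delta$, then
any $s,s'\in H^0(\sA(-\Delta))$ give a relation
$s\otimes\sigma s'-s'\otimes\sigma s$ in
$H^0(\sA)\otimes H^0(\sN\otimes\sA)$. The following converse is the step
which allows us to treat all determinants.

\begin{prop}\label{prop:growth}
Let $\sN$ be a line bundle of degree $e\geq 0$ on $C$, let $m\geq 1$, and set
$M=4m+20+e$. Assume that $g>M(M+e)$. If for a general line bundle $\sA$ with
$\chi(\sA)=m$ there is a nonzero relation in
$H^0(\sA)\otimes H^0(\sN\otimes\sA)$, then $\sN$ has a nonzero rational
section with polar divisor of degree at most $M$.
\end{prop}

\begin{proof}
Denote the space of relations by $R(\sA)$. For $j\geq 0$, let $\nu(j)$ be its
dimension when $\sA$ is general with $\chi(\sA)=j$, so that $\nu(0)=0$, and
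set $\kappa(j)=\nu(j)-\nu(j-1)$ for $j\geq 1$.

View relations as sections on $C\times C$. Given $x\in C$, trivialize $\sA$
and $\sN$ at $x$, and let
$$I(\sA,x)\subseteq H^0(\sA)\oplus H^0(\sN\otimes\sA)$$
be the image of $R(\sA)$ under $\vp\mapsto(\vp(\cdot,x),\vp(x,\cdot))$. The
kernel of this map is $R(\sA(-x))$, so $\dim I(\sA,x)=\kappa(j)$ for general
$(\sA,x)$. Let $\beta(j)\in\{0,1,2\}$ be the rank of the subsheaf of
$\sA\oplus(\sN\otimes\sA)$ generated by $I(\sA,x)$, again for general
$(\sA,x)$. If $y$ is a further general point, then $I(\sA(-y),x)$ is
contained in the kernel of evaluation at $y$ on $I(\sA,x)$, and the pair
$(\sA(-y),x)$ is itself general. Hence, for $j\geq 2$,
\begin{equation}\label{eq:growth}
\kappa(j)\geq\kappa(j-1)+\beta(j).
\end{equation}

In particular, $\kappa$ is nondecreasing, and is strictly increasing once it
is positive. By hypothesis $\nu(m)>0$, so $\kappa(m)\geq 1$. Setting
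$m_1=m+5$, we get $\kappa(j)\geq 6$ for all $j\geq m_1$. Note that
$M=4m_1+e$. If we had $\beta(j)=2$ for all $m_1<j\leq M$, then
\eqref{eq:growth} would give $\kappa(m_1+n)\geq 2n$ for $n\leq M-m_1$, and so
$$\nu(M)\geq(3m_1+e)^2>(4m_1+e)(2m_1+e)=M(M+e)/2.$$
This contradicts Proposition \ref{prop:half}. We may therefore fix $j$ with
$m_1<j\leq M$ and $\beta(j)=1$.

Let $(\sA,x)$ be general with $\chi(\sA)=j$. For a nonzero relation $\vp$ and
general $x$, both $\vp(\cdot,x)$ and $\vp(x,\cdot)$ are nonzero. Thus the
rank-$1$ subsheaf generated by $I(\sA,x)$ is generically the graph of a
nonzero rational section $\sigma$ of $\sN$. If $\Delta$ is the polar divisor
of $\sigma$, then the first projection embeds $I(\sA,x)$ in
$H^0(\sA(-\Delta))$, and so
\begin{equation}\label{eq:six}
h^0(\sA(-\Delta))\geq 6.
\end{equation}

It remains to bound $\deg\Delta$, bearing in mind that $\Delta$ could
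\textit{a priori} depend on $(\sA,x)$. By the classical Brill-Noether
theorem, \eqref{eq:six} implies $\deg\sA(-\Delta)\geq 5g/6+5$, so
$\deg\Delta<g/6+M$. The ratio of two rational sections of $\sN$ satisfying
this bound is a function of degree less than $g/3+2M+e$. This is at most
$g/2$, because $g>M(M+e)\geq 24(M+e)$. As the gonality of $C$ exceeds $g/2$,
the ratio is constant. Thus $\Delta$ is independent of $(\sA,x)$. For general
$\sA$ we then have $h^0(\sA(-\Delta))=\max\{0,j-\deg\Delta\}$, and
\eqref{eq:six} gives $\deg\Delta\leq M$.
\end{proof}

We record the form in which we will apply this.

\begin{cor}\label{cor:dichotomy}
Suppose that $g\geq 36(kk'+4)^2$, and let $\sN$ be a line bundle of degree
$e=k'-k\geq 0$ on $C$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $\sN$ has a nonzero rational section with polar divisor of degree
at most $5kk'+23$;
\item[(b)] for every $m$ with $1\leq m\leq kk'+1$, and general $\sA$ with
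$\chi(\sA)=m$, the multiplication map on
$H^0(\sA)\otimes H^0(\sN\otimes\sA)$ is injective.
\end{enumerate}
\end{cor}

\begin{proof}
We have $e\leq kk'-1$. So for $m\leq kk'+1$, the number $M$ of Proposition
\ref{prop:growth} satisfies $M\leq 5kk'+23$ and $M+e\leq 6kk'+22$, whence
$M(M+e)<g$.
\end{proof}

\subsection{Arbitrary determinants}

\begin{proof}[Proof of Theorem \ref{thm:main} for $r=2$]
Apply Corollary \ref{cor:dichotomy} to $\sN=\omega\otimes\sL^{-1}$. In case
(a), we have
$$12kk'+4k\,\delta(\sL)\leq 20(kk')^2+104kk'\leq g,$$
and Theorem \ref{thm:linear} applies.

In case (b), let $\cZ$ and $\cZ'$ be components of $\cB^k_{2,\sL}$. By
Corollary \ref{cor:split} (i) and (iii), there is an $m$ with
$1\leq m\leq kk'+1$ such that $\cZ\cap\cZ'$ contains $\sE=\sA\oplus\sB$,
where $\sA$ is general with $\chi(\sA)=m$, and $\sB=\sL\otimes\sA^{-1}$. We
have $h^1(\sA)=h^0(\sB)=0$, so
$$H^0(\sE)=H^0(\sA),\qquad
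H^0(\omega\otimes\sE^*)=H^0(\omega\otimes\sB^{-1})=H^0(\sN\otimes\sA).$$
The trace-free Petri map of $\sE$ is thus the multiplication map into the
sections of the summand $\omega\otimes\sA\otimes\sB^{-1}$ of
$\omega\otimes\ad\sE$, and it is injective by (b). By Lemma \ref{lem:petri},
we have $\cZ=\cZ'$, this component has dimension $\rho-g$, and its general
point has exactly $k$ sections. Finally, the lower bound of Proposition
\ref{prop:symplectic} shows that in this case $\rho^1_{\sL}=\rho-g$.
\end{proof}

\section{Complementary results}\label{sec:complement}

We conclude by completing the proof of Theorem \ref{thm:main}, and discussing
the hypotheses on the genus.

\subsection{Higher rank}
When $r\geq 3$, a third summand is available to absorb the determinant, so
that the line bundle $\sN$ may be chosen freely.

\begin{proof}[Proof of Theorem \ref{thm:main} for $r\geq 3$]
Let $\cZ$ and $\cZ'$ be components of $\cB^k_{r,\sL}$. By Corollary
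\ref{cor:split} (i), their intersection has a component of codimension at
most $2kk'$. Let $m\leq kk'+1$ be the integer which Corollary \ref{cor:split}
(iii) provides for this component.

Choose a general line bundle $\sN$ of degree $e$. Those satisfying (a) of
Corollary \ref{cor:dichotomy} form a family of dimension at most
$2(5kk'+23)+e<g$, so $\sN$ satisfies (b). Choose $\sA$ general with
$\chi(\sA)=m$, and set $\sB=\omega\otimes\sN^{-1}\otimes\sA^{-1}$. The line
bundle
$$\sL\otimes\sA^{-1}\otimes\sB^{-1}=\sL\otimes\sN\otimes\omega^{-1}$$
is general of degree $(r-2)(g-1)$. It is therefore the determinant of a
direct sum $\sG$ of $r-2$ line bundles of degree $g-1$ with no cohomology.
Then $\sE=\sA\oplus\sB\oplus\sG$ lies in $\cZ\cap\cZ'$. As before, its
trace-free Petri map is the multiplication map on
$H^0(\sA)\otimes H^0(\sN\otimes\sA)$, so it is injective, and Lemma
\ref{lem:petri} finishes the proof.
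\end{proof}

\subsection{The range of genera}\label{sec:range}
Neither theorem holds without a restriction on $g$. If $h^1(\sL)\geq 2$, then
by Theorem 1.3 of \cite{Os1}, every component of the stack of rank-$2$ pairs
has dimension at least $\rho-g+2\binom{k}{2}$, which exceeds $\rho^1_{\sL}$
for $k\geq 2$. Such determinants exist on every curve once $e\geq g/2+1$.
Taking $k=2$, we get counterexamples with $kk'\leq g+7$. Thus a hypothesis of
the form $g\geq f(kk')$ cannot have $f$ growing more slowly than linearly,
and in this sense the bound of Theorem \ref{thm:linear} for special
determinants is optimal up to a constant factor. Near the limit of
non-emptiness, Koszul-theoretic properties of $\sL$ play a role as well; see
\cite{FO} and \S 9 of \cite{OT}.

The quadratic bound in Theorem \ref{thm:main} has a single source.
Proposition \ref{prop:growth} requires $\sA$ to be general, and to arrange
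this through Corollary \ref{cor:split} (iii), we must allow $\chi(\sA)$ to be
as large as $kk'+1$. A version of Proposition \ref{prop:growth} for line
bundles moving in a subvariety of small codimension could be used with
Corollary \ref{cor:split} (ii) instead. We leave open whether this leads to a
linear bound for all determinants.

\end{document}
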